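\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cf}{\chi_{\mathrm{cf}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tA}{\mathsf A}
\newcommand{\tB}{\mathsf B}
\newcommand{\tC}{\mathsf C}

\title{Colouring Hasse diagrams and box-Delaunay graphs:\\
$n^{\Theta(1/\log\log n)}$ colours in the plane, polynomially many in space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct $n$-element posets of dimension two whose Hasse diagrams have
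independence number $n^{1-\Omega(1/\log\log n)}$, improving Tomon's bound
$n\exp(-\Omega(\sqrt{\log n}))$. We prove that this is optimal up to the implied
constant. Consequently, the worst-case number of colours in a conflict-free
colouring of $n$ points with respect to axis-parallel rectangles is
$n^{\Theta(1/\log\log n)}$. In dimension three we construct Hasse diagrams with
chromatic number $\Omega(n^{1/15})$. In $\R^d$ we show that conflict-free
colouring with respect to boxes can require $n^{1-O(1/d)}$ colours.
\end{abstract}

\section{Introduction}

Logarithms are to base $2$, and $[n]=\{0,\dots,n-1\}$. In every point set,
distinct points differ in every coordinate. For $p,q\in\R^d$, write $p\prec q$
if $p$ is smaller in every coordinate. A finite set $P\subset\R^d$ defines the
following objects.
\begin{itemize}
\item The \emph{Hasse diagram} $H(P)$ joins $p$ and $q$ when $q$ \emph{covers}
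$p$, that is, $p\prec q$ and no $z\in P$ satisfies $p\prec z\prec q$. These are
the Hasse diagrams of the posets of dimension at most $d$.
\item The \emph{box-Delaunay graph} $D(P)$ joins $p$ and $q$ when the
axis-parallel box they span contains no other point of $P$.
\item The \emph{conflict-free chromatic number} $\cf(P)$ is the least number of
colours in a colouring of $P$ such that, in every axis-parallel box meeting $P$,
some colour occurs exactly once.
\end{itemize}
We have $H(P)\subseteq D(P)$, and a conflict-free colouring is a proper colouring
of $D(P)$. So if $|P|=n$, each of the five quantities
\begin{equation}\label{five}
\frac{n}{\alpha(H(P))},\qquad \chi(H(P)),\qquad \frac{n}{\alpha(D(P))},\qquad
\chi(D(P)),\qquad \cf(P)
\end{equation}
lies between the first and the last. The problem of how large they can be goes
back to Even, Lotker, Ron and Smorodinsky \cite{ELRS} and to Har-Peled and
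Smorodinsky \cite{HS}.

\subsection*{Previous results}

\emph{Constructions in the plane.} Chen, Pach, Szegedy and Tardos \cite{CPST}
showed that a random planar set has $\alpha(H(P))=O(n(\log\log n)^2/\log n)$.
Jin, Kwan and Lichev \cite{JKL} sharpened this to $\Theta(n\log\log n/\log n)$.
The best construction I know of is due to Tomon \cite{T1} and has
\[
\alpha(H(P))\le n\,2^{-\Omega(\sqrt{\log n})}.
\]
Tomon \cite{T2} also obtained independence number $n^{1-\Omega(1/\log\log n)}$
in a larger, abstract class, the triangle-free and cross-path-free ordered
graphs. That result does not assert the existence of such point sets.

\emph{Colourings in the plane.} Chan \cite{Chan}, improving on \cite{AEGR},
proved $\cf(P)=O(n^{0.369})$. Chen, Pach, Szegedy and Tardos asked whether
$\alpha(D(P))\ge n^{1-o(1)}$ always holds. The very recent preprint \cite{Sub}
announces a subpolynomial colouring in its title. I have not had access to its
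statements or proofs, and I claim no priority for a bound of the form $n^{o(1)}$.

\emph{Higher dimensions.} For fixed $d\ge3$, the constructions of \cite{T0,JKL}
give polylogarithmic chromatic number, so the best lower bound was again the
planar one of \cite{T1}. Suk and Tomon \cite{ST} constructed Hasse diagrams with
chromatic number $\Omega(n^{1/4})$, but with no bound on the dimension.

\subsection*{Results}

\begin{theorem}\label{plane}
The maximum of each quantity in \eqref{five} over $n$-point sets $P\subset\R^2$
is $n^{\Theta(1/\log\log n)}$. More precisely:
\begin{enumerate}
\item[(a)] For every sufficiently large $n$, some $n$-point set $P\subset\R^2$ has
\[
\alpha(H(P))\le n^{1-1/(50\log\log n)}.
\]
\item[(b)] Every $n$-point set $P\subset\R^2$ has
\[
\chi(H(P))\le n^{(1+o(1))/\log\log n}
\qquad\text{and}\qquad
\cf(P)\le n^{(2+o(1))/\log\log n}.
\]
\end{enumerate}
\end{theorem}

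\begin{theorem}\label{space}
For every $n$, some $n$-point set $P\subset\R^3$ has
$\alpha(H(P))\le 9n^{14/15}$. More generally, if $d\ge3$ and
$r=\lfloor d/3\rfloor$, then some $n$-point set $P\subset\R^d$ has
\[
\alpha(D(P))\le 3(r+2)\,n^{14/(14+r)}.
\]
\end{theorem}

The main new results are the constructions in Theorem~\ref{plane}(a) and
Theorem~\ref{space}. Part (b), proved here in full, shows that the planar
construction is optimal up to the constant in the exponent. Together, the
theorems show that three is the least dimension in which Hasse diagrams can have
polynomial chromatic number. The same holds for conflict-free colouring with
respect to boxes.

\subsection*{Method}

Adin and Roichman \cite{AR} studied the Bruhat covers of a permutation $\pi$ by
viewing them as the edges of a graph on the entries of $\pi$, the \emph{strong
descent graph}. Its edges are empty rectangles, and up to a reflection it is
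$H(P)$ for the diagram $P$ of $\pi$. Thus Theorem~\ref{plane} also describes the
largest chromatic number of a strong descent graph.

Two features of their analysis have counterparts here. First, these triangle-free graphs attain
Tur\'an's bound, because consecutive monotone blocks are completely joined
\cite[\S2]{AR}. Our constructions create such complete bipartite graphs at many
scales at once. Second, the neighbours of a vertex form a sequence of records
\cite[\S4]{AR}. Our upper bound organises these record sequences into forests
and follows them from scale to scale.

We often use the following observation. If $P'\subseteq P$, then an edge of
$H(P)$ with both ends in $P'$ is an edge of $H(P')$. Hence
\begin{equation}\label{mono}
\text{every independent set of $H(P')$ is independent in $H(P)$.}
\end{equation}

\section{The planar construction}

We describe an operation that roughly squares the independence ratio $\rho$ and
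takes the number of points from $n$ to $n^2\rho^{-O(1)}$. After $j$ steps the
ratio is $2^{-\Theta(2^j)}$ and the size is $2^{\Theta(j2^j)}$. To make the
induction work, we use random point sets and a weighted version of the
independence ratio.

We need two known results. The first is a weak form of the theorem of
\cite{CPST} quoted above.

\begin{lemma}[\cite{CPST}]\label{cpst}
If $P$ is the diagram of a uniformly random permutation of $[n]$, then
$\E\,\alpha(H(P))=o(n)$.
\end{lemma}

Say that a function $X$ of independent random variables is \emph{$\sigma^2$-stable}
if changing the $e$-th variable changes $X$ by at most $c_e$, where
$\sum_e c_e^2\le\sigma^2$. The bounded differences inequality \cite{McD} gives
$\E\exp(t(X-\E X))\le\exp(t^2\sigma^2/8)$. If $X_1,\dots,X_M$ are
$\sigma^2$-stable, Jensen's inequality therefore gives
\begin{equation}\label{maxineq}
\E\max_{a}\,(X_a-\E X_a)\le
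\inf_{t>0}\Big(\frac{\ln M}{t}+\frac{t\sigma^2}{8}\Big)\le\sigma\sqrt{\log M}.
\end{equation}

All norms and inner products below are the unnormalised Euclidean ones, also for
matrices. A \emph{pattern} is a subset of $[n]^2$ with at most one point in each
row and each column.

\begin{definition}
A \emph{scheme} with parameters $(n,\mu,\rho,\kappa)$, where $\kappa\ge1$,
consists of finitely many independent, finitely valued random variables $\xi_e$.
They determine a pattern $P\subseteq[n]^2$ and a nonempty family $\cC$ of subsets
of $P$, called \emph{containers}. For some constants $B$ and $V\ge n$ with
$BV=\kappa n^2$, we require the following.
\begin{enumerate}
\item[(S1)] Every independent set of $H(P)$ lies in a container, and
$|\cC|\le2^B$.
\item[(S2)] $\Pr((x,y)\in P)=\mu/n$ for all $x,y\in[n]$. In particular $\mu\le1$.
\item[(S3)] There are constants $c_e$ with $\sum_ec_e^2\le V$ such that, if
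$\xi_e$ alone is changed, then for every old container $C$ some new container
$C'$ satisfies $|C\setminus C'|\le c_e$.
\item[(S4)] For all $f,g:[n]\to\R_{\ge0}$,
\[
M(f,g):=\E\max_{C\in\cC}\sum_{(x,y)\in C}f(x)g(y)\le\rho\,\|f\|\,\|g\|.
\]
\end{enumerate}
\end{definition}

It is enough to check (S4) for bounded weights, with an additive error.

\begin{lemma}\label{trunc}
Suppose that {\rm(S2)} holds and that $M(f,g)\le\theta\|f\|\|g\|+\eta n$ for all
$f,g:[n]\to[0,1]$, where $\theta\ge0$ and $\eta>0$. Then {\rm(S4)} holds with
$\rho=\theta+3\eta^{1/3}$.
\end{lemma}

\begin{proof}
Normalise so that $\|f\|=\|g\|=\sqrt n$, and put $\tau=\eta^{-1/3}$. Obtain
$f',g'$ from $f,g$ by replacing the values greater than $\tau$ by zero. The
hypothesis, applied to $f'/\tau$ and $g'/\tau$, gives
$M(f',g')\le\theta n+\tau^2\eta n$.

The sums of $f$ and $g$ are at most $n$, and the sums of $f-f'$ and $g-g'$ are at
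most $n/\tau$. By (S2),
\[
\E\sum_{(x,y)\in P}\big(f(x)g(y)-f'(x)g'(y)\big)\le 2n/\tau .
\]
Adding the two estimates proves the lemma.
\end{proof}

\begin{proposition}\label{square}
Suppose that there is a scheme with parameters $(n,\mu,\rho,\kappa)$, and let
$m=\lceil2^{15}\kappa\rho^{-12}\rceil$. Then there is a scheme with parameters
$(n^2m^4,\ \mu^2/4,\ 2\rho^2,\ 8\kappa)$.
\end{proposition}

The proof blows points up into antichains and then composes many independent
copies of the result. The composition is of the same kind as the layering in
\cite{T1}. The analysis uses the sampling idea from dense Max-Cut \cite{GGR}.

\begin{proof}
Put $K=m^2$ and $N=nK$. The sets $Kx+[K]$, for $x\in[n]$, are the \emph{blocks}
of $[N]$.

\medskip\noindent\textbf{Step 1: blowing up.}
Take new independent variables $s_x$, $x\in[n]$, uniform on $[2K]$. Replace each
$(x,y)\in P$ by the possibly empty \emph{cluster}
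\[
\{(Kx+a,\ Ky+a'):\ a,a'\in[K],\ a+a'=s_x\}.
\]
This gives a pattern $\widehat P\subseteq[N]^2$, which contains each point of
$[N]^2$ with probability $\mu/(2N)$. Its containers are obtained from those of
$P$ by the same replacement.

Clusters are antichains. So if $q$ covers $p$ in $P$, then every point in the
cluster of $q$ covers every point in the cluster of $p$. An independent set of
$H(\widehat P)$ therefore projects to an independent set of $H(P)$, and (S1)
holds for $\widehat P$ with the same $B$.

Property (S4) holds for $\widehat P$ with the same $\rho$. Indeed, given $f,g$ on
$[N]$, let $F(x)$ and $G(y)$ be the norms of their restrictions to the blocks
with indices $x$ and $y$. By Cauchy--Schwarz, the cluster of $(x,y)$ has weight
at most $F(x)G(y)$. Now apply (S4) for $P$ to $F$ and $G$.

In the sense of (S3), changing $\xi_e$ costs a container at most $c_e$ clusters,
and changing $s_x$ costs it at most one cluster. Since $V+n\le2V$, we obtain:
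\begin{quote}
$(*)$ Fix nonnegative weights on $[N]^2$ such that every possible cluster has
weight at most $K$. Then the maximum weight of a container of $\widehat P$ is
$2K^2V$-stable.
\end{quote}

\medskip\noindent\textbf{Step 2: composing.}
Take $2N$ independent copies $P_i$ and $Q_j$ of $\widehat P$, where $i,j\in[N]$,
and define
\begin{equation}\label{product}
P^+=\{(Ni+x,\ Nj+y):\ (x,j)\in P_i,\ (i,y)\in Q_j\}\subseteq[N^2]^2 .
\end{equation}
Either coordinate of a point determines the other, so $P^+$ is a pattern. Each
point is present with probability $(\mu/2N)^2$, which is (S2) with $\mu^2/4$.
The containers of $P^+$ are obtained by replacing each $P_i$ and each $Q_j$ in
\eqref{product} by one of its containers. There are at most $2^{B^+}$ of them,
where $B^+=2NB$.

The points of $P^+$ with a given $i$ are all its points in a vertical strip. The
map $(Ni+x,Nj+y)\mapsto(x,j)$ is an order isomorphism from them onto a subset of
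$P_i$. If two images are adjacent in $H(P_i)$, then the two points are adjacent
in $H(P^+)$, since any point between them would lie in the same strip. So the
part of an independent set that lies in this strip maps into a container of
$P_i$. The same holds for horizontal strips and the $Q_j$. This proves (S1).

Each point of a $P_i$ or a $Q_j$ contributes to at most one point of $P^+$, and a
cluster has at most $K$ points. So (S3) holds with
$V^+=2N\cdot2K^2V\ge N^2$. Moreover $B^+V^+=8N^2K^2BV=8\kappa N^4$, as required.

\medskip\noindent\textbf{Step 3: reformulating (S4).}
Fix $f,g:[N^2]\to[0,1]$. Given containers $C_i$ of $P_i$ and $C'_j$ of $Q_j$,
define $N\times N$ matrices $u$ and $v$ by
\[
u_{ij}=f(Ni+x)\ \text{ if }(x,j)\in C_i,\qquad
v_{ij}=g(Nj+y)\ \text{ if }(i,y)\in C'_j .
\]
An entry is zero if there is no such $x$ or $y$. Let $\cU$ and $\cV$ be the
random families of all matrices $u$ and $v$ obtained in this way. The largest
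weight of a container of $P^+$ is
\[
Z=\max_{u\in\cU,\ v\in\cV}\ip uv .
\]
We will prove that
\begin{equation}\label{goal}
\E Z\le\rho^2\|f\|\|g\|+5\sqrt{\kappa/m}\;N^2 .
\end{equation}
Since $5\sqrt{\kappa/m}\le\rho^6/27$, Lemma~\ref{trunc} then gives (S4) with
$2\rho^2$.

For a deterministic real matrix $w$, put
\[
X_w=\max_{u\in\cU}\ip uw,\qquad \Phi(w)=\E X_w .
\]
The maximum is taken separately in each row. So (S4) for $\widehat P$ and
Cauchy--Schwarz give the first of the following inequalities, and the second
follows in the same way using columns:
\begin{equation}\label{oneside}
\Phi(w)\le\rho\|f\|\|w\|,\qquad
\E\max_{v\in\cV}\ip wv\le\rho\|w\|\|g\|\qquad(w\ge0\text{ entrywise}).
\end{equation}
Let $a(w)$ be the expectation of a matrix $u\in\cU$ attaining $X_w$, with ties
broken by a fixed rule. Both $\Phi$ and $a$ are deterministic functions. The
entries of $a(w)$ lie in $[0,1]$, and
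\begin{equation}\label{support}
\ip{a(w)}{w}=\Phi(w),\qquad
\ip{a(w)}{z}\le\Phi(z)\quad\text{for every real matrix }z.
\end{equation}
Taking $z=a(w)$ and using \eqref{oneside}, we get
\begin{equation}\label{anorm}
\|a(w)\|\le\rho\|f\|.
\end{equation}

\medskip\noindent\textbf{Step 4: sampling columns.}
Split each block into $m$ intervals of length $m$. Form $S\subseteq[N]$ by
choosing one uniformly random element from each interval, independently of each
other and of everything else. For a matrix $v$, let $v^S_{ij}=m\,v_{ij}$ if
$j\in S$, and let $v^S_{ij}=0$ otherwise. Then $\E_S\,v^S=v$. We claim that every
fixed $v$ with entries in $[0,1]$ satisfies
\begin{equation}\label{sample}
\E_S\,\Phi(v^S-v)\le N^2/\sqrt m .
\end{equation}

Fix the $P_i$ and their containers. Let $u^\circ$ be defined like $u$, but with
all of $P_i$ in place of $C_i$. Containers are unions of clusters. Hence, for
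each $i$ and each block $J$, the restriction of any $u\in\cU$ to $\{i\}\times J$
is either zero or the restriction of $u^\circ$. It follows that
\[
\max_{u\in\cU}\ip{u}{v^S-v}\le
\sum_{i,J}\Big|\sum_{j\in J}u^\circ_{ij}\,(v^S_{ij}-v_{ij})\Big| .
\]
Each inner sum is a sum of $m$ independent centred variables, one for each
interval, and each has absolute value at most $m$. So its expected absolute value
is at most $m^{3/2}$. There are $N^2/m^2$ pairs $(i,J)$. Averaging over the $P_i$
proves \eqref{sample}.

\medskip\noindent\textbf{Step 5: proof of \eqref{goal}.}
Let $\mathcal F$ be the information consisting of $S$ and the variables of the
copies $Q_j$ with $j\in S$. The family $\cW=\{v^S:v\in\cV\}$ is determined by
$\mathcal F$, and $\log|\cW|\le BN/m$. Put $\sigma^2=2NK^2V$. Then
\begin{equation}\label{entropy}
\sigma\sqrt{\log|\cW|}\le\varepsilon N^2,\qquad\text{where }
\varepsilon=\sqrt{2\kappa/m}.
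\end{equation}
Choose $(u^*,v^*)$ attaining $Z$ by a rule that does not involve $S$, and put
$w^*=(v^*)^S\in\cW$. We make three estimates.

First, condition on $\mathcal F$. Every $w\in\cW$ has $\sum_{j\in J}w_{ij}\le K$
for every $i$ and every block $J$. By $(*)$, applied to each of the $N$ copies
$P_i$, the variable $X_w$ is $\sigma^2$-stable. Its conditional mean is
$\Phi(w)$. Thus \eqref{maxineq} and \eqref{entropy} give
\begin{equation}\label{e1}
\E Z=\E\ip{u^*}{w^*}\le\E\,\Phi(w^*)+\E\max_{w\in\cW}\big(X_w-\Phi(w)\big)
\le\E\,\Phi(w^*)+\varepsilon N^2 .
\end{equation}

Second, \eqref{support} gives $\Phi(w^*)\le\ip{a(w^*)}{v^*}+\Phi(w^*-v^*)$. Since
$S$ is independent of $v^*$, \eqref{sample} yields
\begin{equation}\label{e2}
\E\,\Phi(w^*)\le\E\ip{a(w^*)}{v^*}+N^2/\sqrt m .
\end{equation}

Third, condition on $\mathcal F$ again, and for $w\in\cW$ put
\[
Y_w=\max_{v\in\cV}\ \sum_{i}\sum_{j\notin S}a(w)_{ij}\,v_{ij}.
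\]
This is a function of the copies $Q_j$ with $j\notin S$, whose distribution is
unaffected by the conditioning. It is $\sigma^2$-stable by $(*)$, since all point
weights are at most $1$. By \eqref{oneside} and \eqref{anorm}, its conditional
mean is at most $\rho^2\|f\|\|g\|$. The columns in $S$ contribute at most $N^2/m$
to $\ip{a(w^*)}{v^*}$. Using \eqref{maxineq} and \eqref{entropy} once more,
\begin{equation}\label{e3}
\E\ip{a(w^*)}{v^*}\le \frac{N^2}m+\E\max_{w\in\cW}Y_w
\le\frac{N^2}m+\rho^2\|f\|\|g\|+\varepsilon N^2 .
\end{equation}

Since $\kappa\ge1$, we have $2\varepsilon+m^{-1/2}+m^{-1}\le5\sqrt{\kappa/m}$.
So \eqref{e1}, \eqref{e2} and \eqref{e3} prove \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{plane}(a)]
Start with a uniformly random permutation of $[n_0]$, regarded as a single random
variable, and take all independent sets as containers. Properties (S1)--(S3) hold
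with $\mu=1$, $B=n_0$ and $V=n_0^2$. By Lemma~\ref{cpst} and Lemma~\ref{trunc}
with $\theta=0$, we can fix $n_0$ so that (S4) holds with $\rho=2^{-101}$.

Applying Proposition~\ref{square} $j$ times gives a scheme with parameters $n_j$
and
\[
\mu_j=2^{2-2\cdot2^j},\qquad \rho_j=2^{-1-100\cdot2^j},\qquad \kappa_j=8^jn_0 .
\]
The sizes satisfy $\log n_{j+1}=2\log n_j+4800\cdot2^j+O(j+1)$, so
\begin{equation}\label{size}
\log n_j=(2400j+O(1))\,2^j .
\end{equation}
By (S2), $\E|P|=\mu_jn_j>0$. By (S1) and (S4) with $f=g=1$, we have
$\E\,\alpha(H(P))\le\rho_jn_j$. Hence some nonempty outcome $P$ satisfies
\[
\alpha(H(P))\le(\rho_j/\mu_j)\,|P|=2^{-3-98\cdot2^j}|P|,\qquad |P|\le n_j .
\]

Given a large $n$, choose $j$ with $n_j\le n<n_{j+1}$. Place $\lceil n/|P|\rceil$
disjoint copies of $P$ along an antidiagonal. This uses at most $2n$ points.
Delete points until $n$ remain. By \eqref{mono}, the resulting Hasse diagram has
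independence number at most $n\,2^{-98\cdot2^j}$. By \eqref{size}, we have
$j\le\log\log n$ and $\log n\le(4800+o(1))\,j\,2^j$. The claim follows because
$98/4800>1/50$.
\end{proof}

\section{The matching upper bound}

\begin{proposition}\label{indep}
Every $n$-point set $P\subset\R^2$ has
$\alpha(H(P))\ge n^{1-(1+o(1))/\log\log n}$.
\end{proposition}

At each of about $\log n/\log\log n$ scales we partition $P$ into antichains. We
then mark antichains at random. A point is selected if a few antichains
containing it are marked and certain antichains containing its covers are not.
The following lemma decides which scales a point uses.

\subsection{A lemma on sequences}

Let $a_0,\dots,a_T\in[L]$. A pair $(s,h)$, with $0\le s\le T$ and $h\in[L]$,
\emph{serves} the index $t$ if $a_k\ge a_t-h$ for every $k$ between $t$ and $s$,
inclusive.

\begin{lemma}\label{seq}
Let $c>0$. There is a set of pairs, serving every index, whose cost
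$R=\sum_{(s,h)}(h+c)$ satisfies
\[
R\log\frac{R}{2c}\le\sum_{t<T}(a_t-a_{t+1})^+ .
\]
\end{lemma}

\begin{proof}
For an interval $I=\{i,\dots,j\}$ of indices, let $R(I)\ge c$ be the least cost
of a set of pairs serving every index in $I$. Put
\[
\Delta(I)=\sum_{i\le t<j}(a_t-a_{t+1})^+-\Big(\max_Ia-a_j\Big)\ge0,
\qquad
\psi(x)=x\log\frac{x}{2c}+c .
\]
It suffices to prove $\psi(R(I))\le\Delta(I)$, which we do by induction on $|I|$.
The function $\psi$ is convex and vanishes at $c/2$ and at $c$. So it is
nonpositive on $[c/2,c]$ and increasing on $[c,\infty)$. Also
$\psi(x)=2\psi(x/2)+x-c$.

For $k\in I$, write $I_1=\{i,\dots,k\}$ and $I_2=\{k,\dots,j\}$. Choose $k$ to
maximise
\[
h=\min\Big(\max_{I_1}a,\ \max_{I_2}a\Big)-a_k .
\]
If $a$ attains its maximum on $I$ at $s$, then the single pair $(s,h)$ serves all
of $I$. Hence $R(I)\le h+c$. If $h=0$, then $\psi(R(I))=\psi(c)=0$ and we are
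done.

If $h>0$, then $i<k<j$, so the induction hypothesis applies to $I_1$ and $I_2$.
Directly from the definitions,
\[
\Delta(I)=\Delta(I_1)+\Delta(I_2)+h,\qquad
\frac{R(I_1)+R(I_2)}2\ge\max\Big(c,\frac{R(I)}2\Big).
\]
Therefore
\[
\Delta(I)\ge2\psi\Big(\frac{R(I_1)+R(I_2)}2\Big)+h
\ge2\psi\Big(\frac{R(I)}2\Big)+R(I)-c=\psi(R(I)).\qedhere
\]
\end{proof}

\subsection{Record forests}

Assume that $n$ is large and that the first coordinates of the points of $P$ are
$0,\dots,n-1$. Put
\[
L=\lceil\log n\rceil+1,\qquad \beta=\lceil\log L\rceil,\qquad
b=2^\beta\le2L,\qquad T=\lceil(\log n)/\beta\rceil<L .
\]
For $0\le t\le T$, a \emph{$t$-strip} consists of the points $(x,y)\in P$ with a
given value of $\lfloor x/b^{T-t}\rfloor$. There is one $0$-strip, each $t$-strip
splits into at most $b$ strips at level $t+1$, and the $T$-strips are singletons.

Define a rooted forest $F_t$ on $P$. The parent of $q$ is the lowest point of its
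$t$-strip that lies above and to the left of $q$, if there is one. Thus the
ancestors of $q$ are the successive leftward records seen when the strip is
scanned upwards from $q$. The definition implies:
\begin{equation}\label{persist}
\text{if the $F_t$-parent of $q$ is in the $(t+1)$-strip of $q$, it is also the
$F_{t+1}$-parent of $q$.}
\end{equation}

\begin{lemma}\label{records}
If a $t$-strip lies to the right of $p$, then the points of this strip that cover
$p$ lie on a single path towards a root of $F_t$.
\end{lemma}

\begin{proof}
Let $q$ and $q'$ be two such points, with $q$ lower. They are incomparable, so
$q'$ is above and to the left of $q$. Hence $q$ has a parent $z$, which is no
higher than $q'$. We have $p\prec z$. If $z\ne q'$, then $z$ is to the right of
$q'$, since otherwise $p\prec z\prec q'$. So $q'$ is above and to the left of
$z$. Repeating the argument from $z$, we eventually reach $q'$.
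\end{proof}

Let $N_t(q)$ be the number of descendants of $q$ in $F_t$, including $q$. The
\emph{rank} of $q$ at level $t$ is $r_t(q)=\lfloor\log N_t(q)\rfloor\in[L]$. Put
\[
\Lambda(q)=\sum_{t<T}\big(r_t(q)-r_{t+1}(q)\big)^+ .
\]

\begin{lemma}\label{descent}
The average of $\Lambda(q)$ over $q\in P$ is at most $T(\beta+2)=(1+o(1))L$.
\end{lemma}

\begin{proof}
Fix $\lambda>0$ and a $(t+1)$-strip $S'$ inside a $t$-strip $S$. Let $A$ be the
set of $q\in S'$ with $N_t(q)\ge\lambda N_{t+1}(q)$. Let $A'$ consist of the
points of $A$ with no proper $F_t$-ancestor in $A$. The $F_t$-subtrees rooted at
the points of $A'$ are disjoint subsets of $S$.

Each point of $A$ is an $F_t$-descendant of a point of $A'$. The path between
them is monotone in the first coordinate, so it stays in $S'$. By
\eqref{persist} it is also a path in $F_{t+1}$. Thus
\[
|A|\le\sum_{q\in A'}N_{t+1}(q)\le|S|/\lambda .
\]
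Summing over $S'$, at most $bn/\lambda$ points satisfy
$N_t\ge\lambda N_{t+1}$. Now $r_t-r_{t+1}\ge j$ implies
$N_t\ge2^{j-1}N_{t+1}$. So the average of $(r_t-r_{t+1})^+$ is at most
$\sum_{j\ge1}\min(1,b\,2^{1-j})=\beta+2$.
\end{proof}

\subsection{Runs}

Delete from $F_t$ the edges whose ends have different ranks, and call the
components \emph{$t$-runs}. This is a form of the heavy path decomposition
\cite{SlT}. A vertex of rank $r$ has at most one child of rank $r$. So a run is a
path going up and to the left, and in particular it is an antichain. A run of
rank $r$ has fewer than $2^{r+1}$ points. The top points of the $t$-runs of rank
$r$ have disjoint subtrees, so there are at most $n2^{-r}$ such runs.

Call $q$ a \emph{break at level $t$} if it is the top of its $t$-run, or if $t<T$
and its $F_t$-parent lies in a different $(t+1)$-strip. A $t$-run contains at
most $b$ breaks at level $t$. For an integer $j$, let $X_j$ be the set of points
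that are a break at some level at which their rank is at least $j$. Then
\[
|X_j|\le Lb\sum_{r\ge j}n2^{-r}\le4L^2n2^{-j}.
\]

Call a run $C$ of rank $r$ \emph{bad} if $|C\cap X_{r-h}|>L^72^h$ for some
$h\in[L]$. For fixed $t$, $r$ and $h$, at most $4L^{-5}n2^{-r}$ of the $t$-runs
of rank $r$ satisfy this inequality, and they contain at most $8L^{-5}n$ points.
So at most $8n/L^2$ points lie in a bad run at any level.

\begin{lemma}\label{few}
Let $C$ be a $t$-run that is not bad, and fix $(s,h)$. The points $q\in C$ for
which $(s,h)$ serves $t$ in the sequence $r_0(q),\dots,r_T(q)$ lie in at most
$L^72^h$ different $s$-runs.
\end{lemma}

\begin{proof}
Let $r$ be the rank of $C$, let $I$ be the set of levels between $t$ and $s$
inclusive, and let $q$ be such a point. Then $r_k(q)\ge r-h$ for all $k\in I$.

Suppose that $q$ is not a break at any level in $I$. By \eqref{persist}, it has
the same parent $q'$ at all levels in $I$. At each of these levels $q'$ lies in
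the same run as $q$, and so has the same rank. Replace $q$ by $q'$ and repeat.

The process stops at a point of $C$ that lies in the $s$-run of the original
point and is a break at some level in $I$. This point belongs to
$C\cap X_{r-h}$, a set of size at most $L^72^h$.
\end{proof}

\subsection{Selecting an independent set}

\begin{proof}[Proof of Proposition~\ref{indep}]
Call $q$ \emph{good} if it lies in no bad run and
$\Lambda(q)\le(1+1/L)\,T(\beta+2)$. By Lemma~\ref{descent} and Markov's
inequality, the number of good points is at least
\[
\frac n{L+1}-\frac{8n}{L^2}\ge\frac n{2L}.
\]

Put $c=12\log L+2$. For each good $q$, apply Lemma~\ref{seq} to
$r_0(q),\dots,r_T(q)$. This gives a set $\Pi(q)$ of pairs whose cost $R(q)$
satisfies $R(q)\log(R(q)/2c)\le(1+o(1))L$. If $R(q)\ge L/\log L$, the logarithm
is at least $(1-o(1))\log L$. So in all cases, uniformly in $q$,
\begin{equation}\label{cost}
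R(q)\le(1+o(1))\,L/\log L .
\end{equation}

A \emph{label} is a triple $(s,h,C)$, where $C$ is an $s$-run and $h\in[L]$.
Write $C_s(q)$ for the $s$-run containing $q$. A good point $q$ \emph{owns} the
labels $(s,h,C_s(q))$ with $(s,h)\in\Pi(q)$.

Suppose that $p$ and $q$ are good and that $q$ covers $p$. Let $t$ be the first
level at which they lie in different strips. Choose a pair $(s,h)\in\Pi(q)$
serving $t$, and say that $p$ \emph{avoids} the label $(s,h,C_s(q))$. The
antichain $C_s(q)$ does not contain $p$, so no point avoids a label that it owns.

Fix $p$ and $h$. We count the labels with middle entry $h$ that $p$ avoids. There
are at most $L$ choices of $t$, and then at most $b\le2L$ choices of the
$t$-strip of $q$. Ranks are nondecreasing along a path towards a root, so
Lemma~\ref{records} leaves at most $L$ choices of $C_t(q)$. There are at most $L$
choices of $s$, and then Lemma~\ref{few} leaves at most $L^72^h$ choices of
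$C_s(q)$. The total is at most $2L^{11}2^h$.

Mark each label $(s,h,C)$ independently with probability $2^{-h-c}$. Select a
good point if all the labels it owns are marked and none of the labels it avoids
is marked. The selected set is independent in $H(P)$: for each edge between good
points, the upper end owns a label that the lower end avoids.

The labels owned by $p$ are all marked with probability $2^{-R(p)}$.
Independently of this, the probability that $p$ avoids some marked label is at
most $2L^{12}2^{-c}=1/2$. By \eqref{cost}, the expected number of selected points
is at least
\[
\frac n{4L}\,2^{-(1+o(1))L/\log L}=n^{1-(1+o(1))/\log\log n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{plane}(b)]
The function $\log n/\log\log n$ is eventually increasing and tends to infinity.
So Proposition~\ref{indep} gives a number $\delta=n^{-(1+o(1))/\log\log n}$ such
that $\alpha(H(Q))\ge\delta|Q|$ for every planar set $Q$ with at most $n$ points.
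Removing such independent sets repeatedly and using \eqref{mono}, we get
$\chi(H(P))\le1+\delta^{-1}\ln n$.

The graph $D(Q)$ is the union of $H(Q)$ and the Hasse diagram of the mirror image
of $Q$. Take an independent set of $H(Q)$, and inside it take an independent set
for the mirror image. By \eqref{mono}, this gives $\alpha(D(Q))\ge\delta^2|Q|$.

We finish with the standard reduction of \cite{ELRS,HS}. In round $i$, let $Q_i$
be the set of uncoloured points, and give colour $i$ to a largest independent set
of $D(Q_i)$. This takes at most $1+\delta^{-2}\ln n$ rounds. Suppose that the
largest colour $i$ in some rectangle occurs there at least twice. All points of
$Q_i$ in the rectangle have colour $i$. Two of them that span a rectangle of
least area are adjacent in $D(Q_i)$, a contradiction. So the colouring is
conflict-free.
\end{proof}

\section{Three and more dimensions}

Consider the four-letter alphabet $\Sigma=\{\tA0,\tB0,\tB1,\tC1\}$. Each letter
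has a \emph{type} ($\tA$, $\tB$ or $\tC$) and a \emph{bit}. Given a list of $n$
words in $\Sigma^k$, with repetitions allowed, order its entries in three ways:
\begin{enumerate}
\item lexicographically by the string of types, with $\tA<\tC<\tB$, breaking ties
by the order of the list;
\item lexicographically by the string of types, with $\tB<\tA<\tC$, breaking ties
by the reverse order of the list;
\item lexicographically by the string of bits \emph{read from right to left},
with $0<1$, breaking ties arbitrarily.
\end{enumerate}
The positions of an entry in these orders are the coordinates of a point in
$\R^3$. Let $P$ be the resulting set, and identify its points with the entries of
the list. The first two orders show the following.
\begin{quote}
$(**)$ If $w\prec w'$, then their type strings differ, and at the first position
where the types differ, $w$ has $\tA0$ and $w'$ has $\tC1$.
\end{quote}

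The \emph{context} of a word at position $t$ consists of the types of the letters
before $t$ and the bits of the letters after $t$. Each context gives a complete
bipartite subgraph of $H(P)$.

\begin{lemma}\label{biclique}
If $w$ and $w'$ have the same context at $t$, and $w_t=\tA0$ and $w'_t=\tC1$,
then $w'$ covers $w$.
\end{lemma}

\begin{proof}
The entry $w$ precedes $w'$ in all three orders. Suppose that
$w\prec z\prec w'$. By the first order, $z$ has the same types as $w$ before $t$,
and its type at $t$ is $\tA$ or $\tC$. By the third order, $z$ has the same bits
as $w$ after $t$.

If $z_t=\tA0$, then $(**)$ applied to $w\prec z$ gives a position after $t$ where
$w$ has $\tA0$ and $z$ has $\tC1$. This contradicts the equality of their bits.
If $z_t=\tC1$, apply the same argument to $z\prec w'$.
\end{proof}

A \emph{rule} specifies, for each position and each context at that position, one
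forbidden letter, either $\tA0$ or $\tC1$. A word \emph{obeys} the rule if none
of its letters is forbidden in its context. By Lemma~\ref{biclique}, for every
independent set of $H(P)$ there is a rule that all its members obey. Since
$\sum_{t=1}^k3^{t-1}2^{k-t}<3^k$, there are fewer than $2^{3^k}$ rules.

\begin{lemma}\label{contract}
Let $\lambda=(2+\sqrt2)/4$. A uniformly random word in $\Sigma^k$ obeys a given
rule with probability at most $\lambda^{k/2}\le3^{-k/14}$.
\end{lemma}

\begin{proof}
Let $G_t$ be the conditional probability that the rule is obeyed at positions
$1,\dots,t$, given the types at positions $1,\dots,t$ and the bits at positions
$t+1,\dots,k$. Thus $G_0=1$.

Fix a context at $t$. Let $\phi_0$ and $\phi_1$ be the values of $G_{t-1}$ in
this context when the bit at $t$ is $0$ and $1$. Obedience at the positions
before $t$ depends only on the letters before $t$ and the bits from $t$ onwards.
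So, given the context and the whole letter at $t$, its probability is still
$\phi_0$ or $\phi_1$, according to the bit.

Suppose that $\tC1$ is forbidden in this context; the other case is symmetric.
The types $\tA,\tB,\tC$ have probabilities $\frac14,\frac12,\frac14$, and the
corresponding values of $G_t$ are $\phi_0$, $(\phi_0+\phi_1)/2$ and $0$. The
largest eigenvalue of $\left(\begin{smallmatrix}3&1\\1&1\end{smallmatrix}\right)$
is $2+\sqrt2$, so
\[
\E[G_t^2\mid\text{context}]=\frac{3\phi_0^2+2\phi_0\phi_1+\phi_1^2}{8}
\le\lambda\,\frac{\phi_0^2+\phi_1^2}{2}
=\lambda\,\E[G_{t-1}^2\mid\text{context}].
\]
Hence $\E G_k^2\le\lambda^k$, and the required probability is
$\E G_k\le\lambda^{k/2}$. Finally, $\lambda^7=0.330\ldots<1/3$.
\end{proof}

Listing each word once already gives an explicit poset of dimension at most three
with $n=4^k$ elements, whose Hasse diagram has chromatic number at least
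$\lambda^{-k/2}\ge n^{0.057}$. A random list gives a better exponent.

\begin{proof}[Proof of Theorem~\ref{space}]
We may assume that $n\ge2$. Let $k$ be the least integer with
$3^k\ge n^{14/(14+r)}$. Give each of $n$ elements $r$ words from $\Sigma^k$, all
independent and uniformly random. The $i$-th words of the elements form a list,
which we use to define coordinates $3i-2$, $3i-1$ and $3i$. Choose any remaining
coordinates arbitrarily, with distinct values. This gives a set $P\subset\R^d$.

If two points span an empty box in a coordinate projection, they span an empty
box in $\R^d$. So $D(P)$ contains all $r$ of the three-dimensional Hasse
diagrams. For any set that is independent in all of them, there are $r$ rules
such that the $i$-th word of each member obeys the $i$-th rule.

Fix $r$ rules, and let $X$ be the number of elements whose words obey them. By
Lemma~\ref{contract}, $X$ is binomial with mean at most $n3^{-kr/14}\le3^k$.
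Therefore $\E\,2^X\le e^{3^k}\le2^{2\cdot3^k}$, and
\[
\Pr\big(X\ge(r+2)3^k\big)\le2^{-r3^k}.
\]
There are fewer than $2^{r3^k}$ choices of the $r$ rules. So for some outcome,
every set that is independent in all $r$ Hasse diagrams has size less than
\[
(r+2)3^k\le3(r+2)\,n^{14/(14+r)}.
\]
This is the bound on $\alpha(D(P))$. For $d=3$ it is also the stated bound on
$\alpha(H(P))$.
\end{proof}

\section{What remains open}

Theorem~\ref{plane} does not determine the constant in the exponent. For Hasse
diagrams it lies between $1/50$ and $1$.

For $d\ge3$ the exact polynomial exponent is open. Applying the
Erd\H{o}s--Szekeres theorem $d-2$ times gives a subset of size at least
$n^{2^{2-d}}$ on which the first $d-1$ coordinates are monotone functions of one
another. The box-Delaunay graph of this subset is that of a set in the plane, so
Theorem~\ref{plane}(b) gives $\alpha(D(P))\ge n^{2^{2-d}-o(1)}$. The worst-case
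exponent of the independence number therefore lies between $2^{2-d}$ and
$14/(14+\lfloor d/3\rfloor)$.

\end{document}
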